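\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\bJ}{\mathbb J}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fe}{\mathfrak e}
\newcommand{\uL}{{\underline L}}
\newcommand{\cp}{c^{pfh}_d}
\newcommand{\db}{\bar\partial}

\begin{document}
\title{PFH spectral invariants and the symmetric product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spectral invariants of periodic Floer homology (PFH) of a closed surface of any genus are exactly the Hamiltonian spectral invariants of its symmetric product. For the sphere, we deduce G.~Chen's comparison between PFH and link spectral invariants with optimal constants, and we show that this comparison fails in every positive genus. Further consequences are a triangle inequality for PFH spectral invariants and nonzero Hofer-Lipschitz quasimorphisms on the Hamiltonian group of every closed surface of genus at least two. The proof identifies the PFH chain complex with the Floer complex of a smooth, not necessarily Hamiltonian, vector field on the symmetric product.
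\end{abstract}
\tableofcontents

\section{Introduction and Main results}

Let $(\Sigma,\omega)$ be a closed connected surface of genus $g$ and area one, and fix an integer $d>g$. A Hamiltonian $H:S^1\times\Sigma\to\mathbb R$ with time-one map $\varphi_H$ has two families of spectral invariants in degree $d$. The \textbf{PFH spectral invariants} $\cp(H,\mathfrak v)$ \cite{CHS1,CPZ,EH} are indexed by classes $\mathfrak v$ in Hutchings's periodic Floer homology $\widetilde{PFH}(\Sigma,d)$, which has a distinguished unit $\fe$. The \textbf{link spectral invariants} $c_\uL(H,e_\uL)$ \cite{CHMSS} are attached to suitable unions $\uL$ of $d$ disjoint circles. As in \cite{C3}, we normalize them to be $d$ times the invariants of \cite{CHMSS}.

The main theorem of G.~Chen \cite{C3} states that, for a $0$-admissible link on the sphere,
\begin{equation}\label{chen}
\cp(H,\fe)-1\le c_\uL(H,e_\uL)\le \cp(H,\fe).
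\end{equation}
Hence the homogenizations $\mu^{pfh}_d$ and $\mu_\uL$ agree there.

Both theories are modelled on the \textbf{symmetric product} $M=\Sym^d\Sigma$. It carries the continuous Hamiltonian $H^{(d)}(t,\sum x_i)=\sum H(t,x_i)$ and a form $\omega^{(d)}$, induced by $\omega$, which is singular along the diagonal $\Delta$. Link invariants are by definition Lagrangian spectral invariants in $M$. For PFH the relation with $M$ has been conjectural \cite{U2}, \cite[Section 7]{C3}. The difficulty is that the map induced by $\varphi_H$ is not differentiable along $\Delta$, while both generators and holomorphic curves of PFH meet $\Delta$.

Our main result replaces the estimate (\ref{chen}) by an equality that holds for every genus and every class. Let $\omega_n$ be K\"ahler forms smoothing $\omega^{(d)}$ (Definition \ref{smoothing}). Write $c(\cdot,a;\omega_n)$ for the Hamiltonian spectral invariant of $(M,\omega_n)$ at a quantum homology class $a$.

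\begin{thm}\label{main}
For all $g\ge0$ and $d>g$ there is an isomorphism of relatively graded modules over the Novikov ring,
\[
\fJ:QH(M)\to\widetilde{PFH}(\Sigma,d),\qquad \fJ([M])=\fe,
\]
such that for every $H\in C^\infty(S^1\times\Sigma)$ and every $a\ne0$,
\[
\cp(H,\fJ(a))=\lim_{n\to\infty}c(H^{(d)},a;\omega_n).
\]
\end{thm}

The next theorem gives the optimal form of (\ref{chen}) and the exact range of genera in which it holds. Call a link on $\mathbb S^2$ \textbf{monotone} if its $d+1$ complementary regions have equal area. This includes the $0$-admissible links.

\begin{thm}\label{links}
\begin{enumerate}[label=(\alph*)]
\item Let $\Sigma=\mathbb S^2$, and let $h$ be the hyperplane class of $M=\mathbb{CP}^d$. Then $\fJ(h^{*i})=U^i\fe$ for all $i\ge0$. For every monotone link,
\[
0\le\cp(H,\fe)-c_\uL(H,e_\uL)\le\frac d{d+1},
\]
and for each such link both constants are optimal.
\item Let $g\ge1$. For every $0$-admissible link $\uL$ and every nonzero PFH class $\mathfrak v$, the functions $\mu_\uL(\cdot,e_\uL)$ and $\mu_d^{pfh}(\cdot,\mathfrak v)$ are different.
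\end{enumerate}
\end{thm}

\paragraph{Coefficients.}
We work over $\mathbb F=\mathbb Z/2$ with the Novikov field $\Lambda=\mathbb F[[S^{-1},S]$. Multiplication by $S$ raises action by $1$ and degree by $2(d-g+1)$.

\paragraph{Structure of the paper.}
Section \ref{prelim} lists the results we quote, and Section \ref{more} states two further theorems. Section \ref{relsym} translates PFH curves into sections of a bundle of symmetric products. Section \ref{floer} builds a smooth Floer theory on this bundle, and Section \ref{compare} compares it with PFH. The theorems are proved in Section \ref{proofs}. Section \ref{open} says what remains open.

\subsection{Preliminaries}\label{prelim}

\subsubsection{Periodic Floer homology}
We follow the conventions of \cite{C3}. Thus $\omega(X_H,\cdot)=dH$, and \textbf{periodic orbits} are closed orbits of $\partial_t+X_H$ in $S^1\times\Sigma$. This vector field spans the kernel of $\omega_H=\omega+dH\wedge dt$. An \textbf{orbit set} is a finite set of embedded periodic orbits with multiplicities, of total period $d$. It is a \textbf{PFH generator} if its hyperbolic orbits have multiplicity one.

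The complex $\widetilde{PFC}(\Sigma,\varphi_H,d)$ is generated by PFH generators $\alpha$ together with an anchor. An anchor is a relative homology class $Z$ from $\alpha$ to $d$ fixed constant loops, taken modulo classes of zero area. The action is $\mathbb A_H=\int_Z\omega+\int_\alpha H\,dt$.

A loop $j_t$ of complex structures on $\Sigma$ defines an admissible almost complex structure $J$ on $\mathbb R\times S^1\times\Sigma$, whose holomorphic sections solve $\partial_sz+j_t(\partial_tz-X_H)=0$. The differential counts $J$-holomorphic currents of ECH index $I=1$. For $Z$ running from $\alpha_+$ to $\alpha_-$,
\[
I(Z)=c_\tau(Z)+Q_\tau(Z)+CZ^{ech}_\tau(\alpha_+)-CZ^{ech}_\tau(\alpha_-),\qquad CZ^{ech}_\tau(\alpha)=\sum_{(\gamma,m)\in\alpha}\sum_{k=1}^mCZ_\tau(\gamma^k).
\]
The index $I$ is additive, and adding $[\Sigma]$ to $Z$ raises it by $2(d-g+1)$. Below, currents have no components contained in fibres. We use the following facts.

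\begin{enumerate}[label=\textbf{P.\arabic*}]
\item\label{P1} For generic $J$, every current has $I\ge0$, with equality only for unions of trivial cylinders. A current with $I=1$ is a disjoint union $\cC_0\sqcup C$, where $\cC_0$ consists of trivial cylinders with multiplicities and $C$ is embedded and regular with $\ind C=1$. Up to translation, there are finitely many such currents between two generators. Genericity can be achieved without changing $J$ near the periodic orbits. See \cite[Section 9]{H1} and \cite[Proposition 3.7]{H2}.

\item\label{P2} The number $\cp(H,\mathfrak v)$ is independent of $J$ and is $d$-Lipschitz in $H$ for the $C^0$ norm. It belongs to the action spectrum, which has measure zero. For mean-normalized $H$ it depends only on the class of the flow in $\widetilde{Ham}(\Sigma,\omega)$. See \cite{CHS2,CPZ,EH}.

\item\label{P3} Say that $H$ is of \textbf{type $+$} if it is $d$-nondegenerate and each elliptic orbit of period $q\le d$ has rotation number in $(0,q/d)$ modulo $1$. Define \textbf{type $-$} using $(-q/d,0)$. Both types are $C^0$-dense. Let $H$ be of type $-$ and $G$ of type $+$. On the product cobordism from $H$ to $G$, take a generic almost complex structure for which the projection to $\mathbb R\times S^1$ is holomorphic. Then every current has $I\ge0$. The currents with $I=0$ between generators are finitely many embedded regular curves of index zero, and counting them induces the PFH continuation map $\mathfrak I_{H,G}$. See \cite[Theorems 2 and 3, Proposition 3.7, Section 7.1]{C1} and the summary in \cite[Section 1.1]{C2}.

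\item\label{P4} If $H$ is a $C^2$-small Morse function, then $\fe$ is represented by constant orbits at local maxima with their trivial anchors \cite{C2,C3}.
\end{enumerate}
The group $\widetilde{PFH}(\Sigma,d)$ is the direct limit under the maps $\mathfrak I_{H,G}$.

\subsubsection{The symmetric product}
Fix a complex structure $j$ on $\Sigma$, and let $\varpi:\Sigma^d\to M$ be the quotient map. The class $h$ of the divisor $x+\Sym^{d-1}\Sigma$ is ample, and $\varpi^*h=[\omega^{\oplus d}]$. Every holomorphic sphere lies in a fibre of the Abel--Jacobi map, and these fibres are projective spaces. A line in a fibre sweeps out $[\Sigma]$ and has area $1$ and Chern number $d-g+1\ge2$. See \cite{ACGH,Mac}. We write $d^c\rho=-d\rho\circ j$.

\begin{definition}\label{smoothing}
A \textbf{smoothing} of $\omega^{(d)}$ is a sequence of K\"ahler forms $\omega_n$ with $\varpi^*\omega_n=\omega^{\oplus d}+dd^c\rho_n$ such that $\|\rho_n\|_{C^0}\to0$, the $\omega_n$ are bounded below by a fixed K\"ahler form, and on any compact subset of $M\setminus\Delta$ we have $\rho_n=0$ for large $n$.
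\end{definition}

Smoothings exist by the following standard construction (compare \cite{P}). Take a K\"ahler form $\omega_*$ in the class $h$. Then $\omega^{(d)}=\omega_*+dd^c\psi\ge3c\,\omega_*$ for some $c>0$, where $\psi$ is continuous on $M$ and smooth on $\Sigma^d$. Richberg's theorem \cite{R} gives a smooth $\psi'$ within $\delta/2$ of $\psi$ with $\omega_*+dd^c\psi'\ge2c\,\omega_*$. Let $\chi$ be smooth, equal to $1$ near $\Delta$ and to $-1$ on a given compact subset of $M\setminus\Delta$. For small $\delta$, a regularized maximum of $\psi$ and $\psi'+\delta\chi$ is a potential of the required kind.

The ring $QH(M)=H_*(M;\mathbb F)\otimes\Lambda$ does not depend on $n$. We use the usual properties of $c(K,a)=c(K,a;\omega_n)$ \cite{EP,MS}. It is $1$-Lipschitz in $K$, so it extends to continuous $K$, and $c(0,a)$ is the largest exponent of $S$ in $a$. Moreover,
\begin{equation}\label{usual}
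c(K\diamond K',a*a')\le c(K,a)+c(K',a'),\qquad c(\bar K,a)=-\inf\{c(K,a'):\Pi(a,a')\ne0\}.
\end{equation}
Here $\diamond$ is concatenation in time, $\bar K_t=-K_{1-t}$, and $\Pi$ is the $S^0$-coefficient of the intersection pairing.

\subsection{Main results}\label{more}
Theorem \ref{main} transfers the formal properties of Hamiltonian spectral invariants to PFH.

\begin{thm}\label{triangle}
For every $g$, all $\tilde\varphi,\tilde\psi\in\widetilde{Ham}(\Sigma,\omega)$ and all $a,a'\in QH(M)$,
\[
\cp(\tilde\varphi\tilde\psi,\fJ(a*a'))\le\cp(\tilde\varphi,\fJ(a))+\cp(\tilde\psi,\fJ(a')).
\]
In particular, $\cp(\cdot,\fe)$ is subadditive.
\end{thm}

Chen deduced from (\ref{chen}) that $\mu^{pfh}_d(\cdot,\fe)$ is a quasimorphism on $Ham(\mathbb S^2,\omega)$. In higher genus a different class does this job.

\begin{thm}\label{quasi}
Let $g\ge3$ and $d=2g-2$. There is a class $\mathfrak f\in\widetilde{PFH}(\Sigma,d)$ such that $\mu_d^{pfh}(\cdot,\mathfrak f)$ is a homogeneous quasimorphism on $Ham(\Sigma,\omega)$, Lipschitz in Hofer's metric. If $H$ is supported in a sufficiently small disk, then
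\[
\mu^{pfh}_d(\varphi_H,\mathfrak f)=-d\int_0^1\!\!\int_\Sigma H\,\omega\,dt .
\]
Consequently, the Hamiltonian group of every closed surface of genus at least two has a nonzero Hofer-Lipschitz homogeneous quasimorphism.
\end{thm}

\paragraph{Related results.}
The correspondence between curves in a fibred four-manifold and sections of its relative symmetric product is due to Donaldson and Smith \cite{DS}. Usher \cite{U1} used smooth approximations of the induced almost complex structure to identify the two counts for closed four-manifolds. Following Salamon \cite{Sal}, Usher \cite{U2} defined a Floer homology of $M$ using vortices and left its comparison with PFH open. He observed in an example that a repeated hyperbolic orbit disappears when the induced map is smoothed, and Definition \ref{regularization} builds on that observation. The local models we use near periodic orbits appear in \cite{H1,LT}.

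Theorem \ref{main} proves, with $\mathbb Z/2$ coefficients, the module isomorphism between $QH(M)$ and PFH conjectured in \cite[Section 7]{C3}, and matches the spectral invariants. The invariants $c(H^{(d)},[M])$ for $\mathbb{CP}^d$ were used in \cite{CHMSS} to construct quasimorphisms. For $0$-admissible links, the constant $d/(d+1)$ can also be extracted from Chen's computation of the open-closed morphism. Our proof does not use that morphism. Edtmair \cite{E2} used Chen's inequalities in all genera to bound the error in the Weyl law for links. His bound depends on $H$, so it is consistent with Theorem \ref{links}(b).

The deduction of Theorem \ref{quasi} follows Entov and Polterovich \cite{EP,EP2}. Py \cite{Py} constructed Calabi quasimorphisms for $g\ge2$, but Khanevsky \cite{K} showed that they are not Hofer continuous. We know of no earlier Hofer-Lipschitz example on these surfaces.

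\paragraph{Outline of the proof.}
PFH curves solve a Floer equation on $M$ whose inhomogeneous term is only continuous. We approximate this term uniformly by a smooth one, without requiring it to be Hamiltonian. The usual energy identity is then lost. We replace it by an averaged energy, which is lower semicontinuous and so stays almost positive under perturbation. This gives a smooth Floer theory whose homology is $QH(M)$.

Next, a degree argument shows that each current counted by PFH persists as an odd number of smooth solutions, so the two chain complexes are equal. Finally, we connect the PFH equation to a Hamiltonian Floer equation through a thin neck on which solutions are holomorphic. The resulting continuation maps shift the action arbitrarily little.

\section{The relative symmetric product}\label{relsym}

\subsection{The tautological correspondence}
Let $B=\mathbb R\times S^1$, with coordinate $b=s+\mathrm it$ and $\db=\partial_s+\mathrm i\partial_t$. A smooth family $j_b$ of complex structures on $\Sigma$ defines a smooth bundle $\cM\to B$ with fibres $\Sym^d(\Sigma,j_b)$ \cite{DS}. Near a point of multiplicity $m$ in a divisor, choose a fibrewise holomorphic coordinate $z$ on $B\times\Sigma$. The power sums $\sigma_k=\sum z_i^k$, $1\le k\le m$, of the nearby points are fibrewise holomorphic coordinates on $\cM$. The quotient map $\varpi:B\times\Sigma^d\to\cM$ is smooth.

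A \textbf{structure} is a continuous almost complex structure on $\cM$ that is the given one on the fibres and makes the projection holomorphic. Its \textbf{solutions} are its holomorphic sections of class $W^{1,p}_{loc}$, $p>2$. Locally they solve $\db\sigma=N(b,\sigma)$ with $N$ continuous. Structures form an affine space over the vertical vector fields, and we give them the uniform topology.

Gromov compactness holds in this setting \cite{IS}. If structures converge and their solutions have locally bounded $\int|du|^2$, then a subsequence converges in $W^{1,p}_{loc}$ off a discrete set. At the points of this set, trees of holomorphic spheres in the fibres bubble off, with no loss of area or homology.

Call a smooth almost complex structure $J$ on $B\times\Sigma$ \textbf{fibred} if it induces $j_b$ and makes the projection holomorphic. Its holomorphic sections solve $\db z=\nu(b,z)$ with $\nu$ smooth. It induces a structure $J^{(d)}$, given by
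\begin{equation}\label{induced}
\db\sigma_k=k\sum_iz_i^{k-1}\nu(b,z_i).
\end{equation}
The following lemma goes back to \cite{DS}. We include a proof because we need it for sections contained in $\Delta$.

\begin{lemma}\label{taut}
Over any open subset of $B$, solutions of $J^{(d)}$ correspond bijectively to $J$-holomorphic currents of degree $d$.
\end{lemma}
\begin{proof}
A current defines a continuous section that solves (\ref{induced}) off a discrete set, hence everywhere.

Conversely, consider a solution over a small disk, and one cluster $z_1,\dots,z_m$ of its points. Let $r$ be the largest number of distinct points in the cluster, attained on an open set $W$. On $W$, the equation for $\sigma_1$ shows that each of the distinct points $\zeta_1,\dots,\zeta_r$ solves $\db\zeta=\nu(b,\zeta)$. The function
\[
V=\sum_{|A|=r}\ \prod_{i<i'\in A}(z_i-z_{i'})^2
\]
is a polynomial in the $\sigma_k$ and vanishes exactly off $W$. On $W$ it is a locally constant multiple of $\prod_{i<i'}(\zeta_i-\zeta_{i'})^2$. Since $\nu$ is Lipschitz, $|\db V|\le C|V|$ almost everywhere. By the similarity principle, the zeros of $V$ are isolated.

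Near a zero $b_0$, each branch $\zeta_i$ is a continuous function of $w$, where $w^k=b-b_0$ for some $k$. It defines a $J$-holomorphic map for $w\ne0$, and the singularity at $w=0$ is removable.
\end{proof}

\subsection{Flat pairs and the index}
Call $(H,J)$ a \textbf{flat pair} if $H$ is $d$-nondegenerate and, along each embedded orbit of period at most $d$, there is an $s$-independent coordinate $z$ in which
\[
\nu=\theta z\quad(\text{elliptic case},\ \theta\in\mathbb R),\qquad \nu=\theta\bar z\quad(\text{hyperbolic case},\ \theta>0).
\]
For a negative hyperbolic orbit, $z$ is defined up to sign.

To obtain a flat pair from a $d$-nondegenerate $H$, choose Darboux coordinates along each orbit in which the linearized flow is autonomous. Then cut off the higher order terms of $H$, and take $j_t$ standard in these coordinates. This is a $C^2$-small change that preserves the orbits of period at most $d$ and their linearizations. In particular, it preserves the types in \ref{P3}.

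Each orbit set $\alpha$ is an $s$-independent solution of $J^{(d)}$. Fix small, disjoint, closed, $s$-invariant tubular neighbourhoods $\cN_\alpha$ of these finitely many solutions. Near an elliptic orbit, (\ref{induced}) reads $\db\sigma_k=k\theta\sigma_k$. Hence, if $\alpha$ is a PFH generator, the equation on $\cN_\alpha$ is a smooth \emph{linear} Floer equation with invertible asymptotic operator.

If $\alpha$ is not a generator, choose a hyperbolic orbit of multiplicity at least two in $\alpha$. Let $P=\sum z_i^2$, the sum running over all points near that orbit. Then $P$ is a sum of coordinates $\sigma_2$, and on $\cN_\alpha$
\begin{equation}\label{drift}
\db P=2\theta\sum|z_i|^2\ge0 .
\end{equation}

\begin{definition}\label{regularization}
A \textbf{regularization} of a flat pair is a smooth $s$-invariant structure with two properties. It equals $J^{(d)}$ near $\cN_\alpha$ when $\alpha$ is a generator. When $\alpha$ is not a generator, the right side of its equation for $\db P$ has strictly positive real part on $\cN_\alpha$.
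\end{definition}

Regularizations exist arbitrarily close to $J^{(d)}$. Indeed, by (\ref{drift}) it suffices to add a small positive constant to the equation for $\sigma_2$ on the sets $\cN_\alpha$ of the second kind, cut off, and approximate by a smooth structure.

\begin{lemma}\label{index}
Let $u$ be a section asymptotic to generators $\alpha_\pm$ of flat pairs, and let $Z$ be the class it sweeps out. Then its Fredholm index is $I(Z)$.
\end{lemma}
\begin{proof}
Homotope $u$ so that, on the ends, each orbit of multiplicity $m$ is replaced by $m$ distinct nearby points that are constant in the trivialization $\tau$. Make $u$ transverse to $\Delta$. It then sweeps out an embedded $\tau$-representative $C$ of $Z$ with $u\cdot\Delta$ branch points, counted with signs. Push $C$ off along a vertical vector field extending $\tau$. The result meets $C$ at the zeros of the field and once near each branch point. Thus $Q_\tau=c_\tau+u\cdot\Delta$.

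The trivialization $\tau$ induces a trivialization of $(\det T^{vert}\cM)^{\otimes2}$ on the ends. The squared Jacobian of $\varpi$ is the discriminant, which vanishes simply along $\Delta$. So the relative Chern number of this line bundle along $u$ is $2c_\tau+u\cdot\Delta=c_\tau+Q_\tau$. The Fredholm index is this number plus the difference of the Conley--Zehnder indices at the ends.

An orbit $\gamma$ of period $q$ and multiplicity $m$ contributes one asymptotic operator on $\mathbb R/q\mathbb Z$ for each $\sigma_k$, with index $CZ_\tau(\gamma^k)$. It remains to regard such an operator as one of rank $q$ over $S^1$. By spectral flow, this changes its index by a constant depending only on $q$. Complex conjugation negates both indices, so the constant is zero. Summing over $\gamma$ and $k$ gives $CZ_\tau^{ech}(\alpha_\pm)$.
\end{proof}

\subsection{The local count}
Fix $p>2$ with $p(d-1)<2d$.

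\begin{prop}\label{local}
Let $J$ be fibred and given by flat pairs on the ends. Let $\cC=\cC_0\sqcup C$ be a current between generators, with $C$ embedded and regular. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item $J$ is $s$-invariant, $\cC_0$ consists of trivial cylinders, and $\ind C=I(\cC)=1$;
\item $\cC_0=\emptyset$ and $\ind C=I(\cC)=0$.
\end{enumerate}
Then the section $u$ of $\cC$ has arbitrarily small $W^{1,p}$-neighbourhoods with the following property. Let $\bJ$ be a smooth structure whose solutions are regular, which is a regularization in case (a) and agrees with regularizations outside a fixed compact set in case (b). If $\bJ$ is close enough to $J^{(d)}$, then the neighbourhood contains an odd number of its solutions, counted modulo translation in case (a).
\end{prop}

\begin{proof}
Choose fibrewise holomorphic coordinates near $u$, with values in a complex vector bundle over $B$, which are the power sums on the ends. The equation for $u+\xi$ is
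\[
\mathcal F(\xi):=\db(u+\xi)-N(b,u+\xi)=0,\qquad \mathcal F:W^{1,p}\to L^p .
\]
The function $N$ is linear for large $|s|$. It is smooth near $u$ except over the finitely many branch values of $C$. Multiply covered trivial cylinders cause no singularity, because their orbits are elliptic.

\emph{Step 1: $\mathcal F$ is differentiable at $0$.} Consider a branch point of order $m$, placed at $b=z=0$. Since $C$ is embedded, it has the form $b=w^m$, $z=cw+o(|w|)$ with $c\ne0$. So the $m$ points of $u(b)$ near $z=0$ have size and mutual distances comparable to $|b|^{1/m}$.

For $|\xi|\le c'|b|$, Rouch\'e's theorem shows that the points of $u+\xi$ are holomorphic functions of $\xi$ of size $O(|b|^{1/m})$. By Cauchy's estimates, after shrinking $c'$, their first and second derivatives are $O(|b|^{1/m-1})$ and $O(|b|^{1/m-2})$. For $|\xi|\ge c'|b|$, the points are $O(|\xi|^{1/m})$. As $N$ is a smooth function of the points, in both cases
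\[
|N(u+\xi)-N(u)-dN(u)\xi|\le C|\xi|\,|b|^{1/m-1}\min(1,|\xi|/|b|).
\]
By the choice of $p$, we have $|b|^{1/m-1}\in L^p$. Dominated convergence shows that the $L^p$ norm of the remainder is $o(\|\xi\|_{C^0})$. The derivative $D_u=\db-dN(u)$ is a compact perturbation of a smooth Cauchy--Riemann operator, and its index is $I(\cC)$ by Lemma \ref{index}.

\emph{Step 2: $D_u$ is surjective.} Let $D_C$ be the normal operator of $C$, and let $D_0$ be the linearized operator at the section of $\cC_0$. The operator $D_0$ is translation invariant and nondegenerate, hence invertible. So $D_0\oplus D_C$ is surjective of index $\ind C$.

Off the branch values, the vertical bundle of $C$ is its normal bundle, and $D_u$ is identified with $D_0\oplus D_C$. Explicitly, a vertical variation $(\zeta_i)$ of the points of $C$ gives $\xi_k=k\sum z_i^{k-1}\zeta_i$. Near a branch point, its normal component has size comparable to $|w|^{m-1}|\zeta_i|$.

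We claim that this identifies the local $W^{1,p}$ solutions of the two homogeneous equations across a branch value. If $\xi$ is bounded, then $\zeta_i=O(|w|^{1-m})$ by Step 1. The normal section is then bounded, so it extends smoothly. Conversely, a smooth normal solution has $\zeta_i=O(|b|^{1/m-1})$. By (\ref{induced}), both $\xi$ and $\db\xi$ are then in $L^p$ on the punctured disk, so $\xi\in W^{1,p}$. This proves the claim.

Let $\mathcal Y$ be the space of $L^p$ sections with compact support away from the branch values. It is dense in the targets of both operators. Let $\mathcal V$ and $\mathcal V'$ be its preimages under $D_u$ and $D_0\oplus D_C$. The restricted maps $\mathcal V\to\mathcal Y$ and $\mathcal V'\to\mathcal Y$ have the same kernels and the same indices as the original operators.

Elements of $\mathcal V'$ decay exponentially on the ends, and so do the associated variations of the power sums. With the claim, this gives $\mathcal V'\subset\mathcal V$. Therefore
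\[
\dim\mathcal V/\mathcal V'=I(\cC)-\ind C=0 .
\]
So the two operators have the same kernel, and $D_u$ is surjective.

\emph{Step 3: the degree.} In case (a), the kernel is spanned by $\partial_su$. Choose a smooth compactly supported $\phi$ with $\langle\partial_su,\phi\rangle_{L^2}\ne0$, and add the component $\langle\xi,\phi\rangle_{L^2}$ to $\mathcal F$. Each translation orbit passing close to $u$ meets this slice once near $u$, transversely.

In both cases the derivative $D$ of $\mathcal F$ at $0$ is now invertible. The map $D^{-1}\mathcal F$ is the identity plus a compact continuous map, because the nonlinearity is supported over a compact part of $B$. On a small sphere it differs from the identity by at most half the radius.

The corresponding map for $\bJ$ has the same form. It converges uniformly to $D^{-1}\mathcal F$ on the ball as $\bJ\to J^{(d)}$. So its Leray--Schauder degree is $1$. Its zeros are nondegenerate, so their number is odd.
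\end{proof}

\section{Floer homology of a regularization}\label{floer}

\subsection{The averaged energy}
Fix a flat pair. Let $\omega_H^\times$ be the sum of the $d$ pullbacks of $\omega_H$ to $B\times\Sigma^d$. Define $d^c$ on this space using the almost complex structure induced by $J$.

\begin{lemma}\label{potential}
There are a smooth closed form $\Omega$ on $\cM$, K\"ahler on the fibres, and smooth symmetric functions $\rho,f,f'$ on $B\times\Sigma^d$, all independent of $s$, such that
\[
\omega_H^\times=\varpi^*\Omega+d(d^c\rho+f\,dt+f'ds).
\]
\end{lemma}
\begin{proof}
Recall that $\varpi^*$ identifies real cohomology with the symmetric part upstairs. Choose a smooth loop of K\"ahler forms in the class $h$. Extend it to a closed form $\Omega$ over $S^1$ with $\omega_H^\times-\varpi^*\Omega=d\lambda$, where $\lambda$ is symmetric.

The $dd^c$-lemma on the fibres $\Sigma^d$ gives a symmetric $\rho$ such that $\lambda-d^c\rho$ is closed on fibres. After adding to $\Omega$ the differential of a fibrewise closed one-form, we may assume it is exact on fibres. Subtracting an exact form then leaves a combination of $ds$ and $dt$.
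\end{proof}

The functions $\rho$ and $f$ descend to continuous functions on $\cM$. For a weight $\kappa(s)\ge0$ and a section $u$, define
\[
E_\kappa(u)=\int\kappa\,u^*\Omega+\int\big(\kappa''\rho(u)-\kappa'f(u)\big)\,ds\,dt .
\]
No derivative of $\rho$ or $f$ appears here. We need two properties.

First, if $u$ is the section of a $J$-holomorphic current $\cC$, then
\begin{equation}\label{energy}
E_\kappa(u)=\int_\cC\kappa\,\omega_H\ge0 .
\end{equation}
To see this, lift $u$ to a smooth holomorphic map from a branched cover of the base to $B\times\Sigma^d$. Then apply Lemma \ref{potential} and integrate by parts.

Second, solutions of structures in a bounded set satisfy
\begin{equation}\label{coercive}
u^*\Omega\ge(c|du|^2-C)\,ds\wedge dt ,
\end{equation}
because $\Omega$ tames the fibres.

Fix an even smooth function $\kappa$, positive exactly on $(-1,1)$ and decreasing on $[0,1]$, whose integer translates sum to $1$. For $l\in\mathbb Z$ put $e_l(u)=E_{\kappa(\cdot-l)}(u)$.

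\begin{lemma}\label{quiet}
There are $\hbar,\epsilon>0$ such that the following hold for every solution $u$ of a structure within $\epsilon$ of $J^{(d)}$.
\begin{enumerate}[label=(\roman*)]
\item If $e_l(u)<\hbar$, then $u$ maps $[l-\frac12,l+\frac12]\times S^1$ into some $\cN_\alpha$.
\item If $e_l(u)<\hbar$ for $l_1\le l\le l_2$, then $\sum_{l=l_1}^{l_2}e_l(u)\ge-\hbar/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that structures converge to $J^{(d)}$ and that solutions $u_i$ satisfy $\limsup e_0(u_i)\le0$. By (\ref{coercive}), a subsequence converges over $(-1,1)\times S^1$, modulo bubbling, to a solution $u$.

Apply Fatou's lemma to the first term of $E_\kappa$, using (\ref{coercive}), and bounded convergence to the second. This shows that $e_0(u)$ plus the $\kappa$-weighted area of the bubbles is at most $\liminf e_0(u_i)$. Lemma \ref{taut} and (\ref{energy}) apply to $u$, after approximating $\kappa$ by weights with smaller support. So there are no bubbles, and the current of $u$ has zero $\omega_H$-area. Thus $u$ is an orbit set, and $u_i\to u$ in $W^{1,p}_{loc}$. This proves (i) for some $\hbar$ and all small $\epsilon$.

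Fix this $\hbar$ and suppose that (ii) fails along a sequence with $\epsilon\to0$. Discarding positive terms at both ends of the sum, we may assume $e_{l_1},e_{l_2}\le0$. By (i), $u_i$ stays in a single $\cN_\alpha$ over $[l_1,l_2]$. By the previous paragraph, $u_i$ converges to $\alpha$ near both $l_1$ and $l_2$.

The sum is $E_\chi(u_i)$ for a weight $\chi$ equal to $1$ on $[l_1,l_2]$. Since $\Omega$ is exact on $\cN_\alpha$, Stokes's theorem shows that the integral of $u_i^*\Omega$ over $[l_1,l_2]\times S^1$ tends to zero. The two outer pieces of $\int\chi\,u_i^*\Omega$ have nonnegative lower limit, by Fatou's lemma. The terms with $\chi'$ and $\chi''$ converge to their value at the constant solution $\alpha$, which is zero. So the sum has nonnegative lower limit, a contradiction.
\end{proof}

\subsection{Compactness and invariance}
An \textbf{end} is a structure of one of two kinds:
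\begin{itemize}
\item a regularization of a flat pair that lies within the $\epsilon$ of Lemma \ref{quiet};
\item Floer's equation for a nondegenerate Hamiltonian $K$ on $(M,\omega_n,j)$.
\end{itemize}
For the second kind we take $\Omega=\omega_n+dK\wedge dt$ and $\rho=f=0$, and Lemma \ref{quiet} is standard.

An $s$-independent solution has $e_l=0$. By Lemma \ref{quiet}(i) and Definition \ref{regularization}, the $s$-independent solutions of an end of the first kind are therefore exactly the PFH generators. A \textbf{cobordism} is a structure that agrees with one end for $s\ge R$ and with another for $s\le-R$.

\begin{prop}\label{compact}
Let $\bJ_i$ be smooth cobordisms with a common $R$, converging to a structure $\bJ_\infty$. Let $u_i$ be solutions of a fixed index between fixed generators.
\begin{enumerate}[label=(\alph*)]
\item If the ends do not depend on $i$, then $\int|\partial_su_i|^2$ is bounded.
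\item Suppose that each end is either a fixed end of the second kind, or a regularization converging to some $J^{(d)}$. Then a subsequence converges to a finite chain of solutions of $\bJ_\infty$ and of its ends, with holomorphic spheres attached. The relative homology class is preserved. On a PFH end, the chain breaks along orbit sets, which need not be generators.
\end{enumerate}
\end{prop}
\begin{proof}
The forms $\Omega$ of the two ends are cohomologous. Extend them to a closed form that tames the fibres, and extend $\rho$ and $f$ continuously. Let $E_*$ be the energy for the weight $\sum_{|l|\le R+1}\kappa(\cdot-l)$. By (\ref{coercive}), $E_*$ is bounded below, and an upper bound for $E_*$ bounds the energy over $[-R-1,R+1]$.

The total $E_*+\sum_{|l|>R+1}e_l$ equals $\int u_i^*\Omega$ plus a constant determined by the two generators. By monotonicity it is determined by the generators and the index.

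Call $l$ \textbf{loud} if $e_l\ge\hbar$, and \textbf{quiet} otherwise. The number of maximal runs of quiet integers exceeds the number of loud integers by at most two. By Lemma \ref{quiet}(ii), the total is therefore at least
\[
E_*+\sum_{l\text{ loud}}(e_l-\hbar/2)-\hbar .
\]
This bounds $E_*$, the number of loud integers, and every $e_l$. So $\int|du_i|^2$ is uniformly bounded on cylinders of unit length. Outside a set of bounded total length, $u_i$ lies in the sets $\cN_\alpha$.

(a) Consider a quiet run in $\cN_\alpha$. If $\alpha$ is not a generator, then $\int_{S^1}\operatorname{Re}P(u_i)\,dt$ increases in $s$ at a definite rate. Since $P$ is bounded, the run has bounded length. If $\alpha$ is a generator, the equation on $\cN_\alpha$ is an ordinary Floer equation. The energy of the run is then a difference of two local actions, and these are bounded by the local energy bounds.

(b) Apply Gromov compactness around $[-R,R]$ and around each cluster of loud integers that stay a bounded distance apart. Each limit lies in some $\cN_\alpha$ on each of its ends. It has finite energy by Stokes's theorem, so it is asymptotic to $\alpha$. Consecutive limits are joined by a quiet run, so they share their asymptotic orbit set. No homology is lost along that run, since $\cN_\alpha$ retracts onto $\alpha$.
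\end{proof}

The estimate in the proof is uniform for compact families of cobordisms. It is also uniform when a neck modelled on an end is stretched, since the part not modelled on ends has bounded length.

With these bounds, the usual construction of Floer homology \cite{FHS,MS} applies to ends of both kinds. The equations are smooth, and near each generator they are nondegenerate Floer equations, so the usual Fredholm theory, exponential decay and gluing hold. A nonconstant trajectory of a regularization must leave the linear neighbourhoods of the generators. Transversality is therefore achieved by small $s$-invariant perturbations away from them, as in \cite{FHS}. For ends of the second kind we perturb $K$, and for cobordisms we perturb over a compact set. A sphere bubble lowers the index by at least $2(d-g+1)\ge4$, so none appears in the moduli spaces we need.

Thus every generic end $\bJ$ has a Floer complex $CF(\bJ)$ over $\Lambda$, generated by its anchored generators. Generic cobordisms give continuation maps, with anchors transported along the constant loops. Any two cobordisms with the same ends are homotopic, since the space of complex structures on $\Sigma$ is contractible. So the continuation maps on homology are canonical, compose correctly, and are isomorphisms.

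For ends of the second kind, $CF(\bJ)$ is the Hamiltonian Floer complex. The PSS maps commute with the continuation maps, for all $n$ at once, because the holomorphic caps all use the same $j$. We obtain canonical isomorphisms
\begin{equation}\label{Phi}
\Phi_\bJ:QH(M)\to H_*(CF(\bJ))
\end{equation}
that commute with all continuation maps.

\section{Comparison with PFH}\label{compare}

From now on flat pairs are generic in the sense of \ref{P1}. A statement holds for \textbf{fine} regularizations if it holds for all generic ones sufficiently close to $J^{(d)}$.

\subsection{Differentials and continuation maps}

\begin{prop}\label{same}
For a fine regularization $\bJ$ of $(H,J)$, we have $CF(\bJ)=\widetilde{PFC}(\Sigma,\varphi_H,d)$ as chain complexes. If $H$ is of type $-$ and $G$ is of type $+$, then the continuation map between fine regularizations is $\mathfrak I_{H,G}$.
\end{prop}
\begin{proof}
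The generators agree, and the relative gradings agree by Lemma \ref{index}. There are finitely many generators up to the action of $S$. So it suffices to fix two generators and a sequence $\bJ_i\to J^{(d)}$, and to compare the counts for large $i$.

Let $u_i$ be solutions of index one. By Proposition \ref{compact}(b) and Lemma \ref{taut}, a subsequence converges to a chain of currents and spheres of total ECH index one. By \ref{P1}, each nontrivial current contributes at least $1$. Each sphere contributes at least $4$. So there is exactly one nontrivial current, with section $u$, and there is no sphere.

After translation, $u_i\to u$ in $W^{1,p}_{loc}$. Outside a fixed compact set, $u_i$ lies in the linear neighbourhoods of its asymptotes, so it decays at a uniform exponential rate. Hence $u_i\to u$ in $W^{1,p}$.

Thus, for large $i$, every solution of index one lies, up to translation, near one of the finitely many currents counted by the PFH differential. By Proposition \ref{local}(a), each of these currents accounts for an odd number of solutions. So the differentials agree.

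For the second statement, take $J$ on the cobordism as in \ref{P3}. Approximate $J^{(d)}$ by generic smooth cobordisms between the given regularizations. By \ref{P1} and \ref{P3}, a limit of solutions of index zero is a single embedded curve with $I=0$. Now argue as above, using Proposition \ref{local}(b).
\end{proof}

Fix a flat pair with Hamiltonian $H_0$ of type $-$. By Proposition \ref{same}, for every flat pair with $G$ of type $+$ and all fine regularizations $\bJ_0,\bJ$ of the two pairs,
\[
\mathfrak I_{H_0,G}\circ\Phi_{\bJ_0}=\Phi_{\bJ}.
\]
Varying one regularization at a time shows that neither side depends on them. Hence the maps (\ref{Phi}) define a single isomorphism
\[
\fJ:QH(M)\to\widetilde{PFH}(\Sigma,d),
\]
which is represented by $\Phi_\bJ$ for every flat pair of type $+$.

\subsection{The action filtration}
Norms below are $C^0$ norms. The vector field $X_K$ is defined and measured using $\omega_n$, and $X_H$ is measured using $\omega$ and $j$.

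\begin{prop}\label{action}
Let $(H,J)$ be a flat pair of type $+$, and let $K$ be a generic Hamiltonian on $(M,\omega_n)$. For every $r>0$ and $a\ne0$,
\[
|\cp(H,\fJ(a))-c(K,a;\omega_n)|\le\delta:=\|K-H^{(d)}\|+r\big(\|X_K\|^2+d\|X_H\|^2\big)+\frac{\|\rho_n\|}r .
\]
\end{prop}
\begin{proof}
Choose a cutoff $\beta(s)\in[0,1]$ that vanishes for $|s|\le r$ and equals $1$ for $|s|\ge2r$. Define a structure $\bJ_\infty$ as follows.
\begin{itemize}
\item For $s\ge0$, use the equation $\partial_su+j(\partial_tu-\beta X_K)=0$ on $M$.
\item For $s\le0$, use the structure induced by $\partial_sz+j_{s,t}(\partial_tz-\beta X_H)=0$ on $\Sigma$. Here $j_{s,t}=j$ for $s\ge-2r$, and $j_{s,t}=j_t$ for $s\ll0$.
\end{itemize}
The two definitions agree on the neck $|s|\le r$, where solutions are holomorphic maps to $M$.

Consider a chain of solutions and spheres as in Proposition \ref{compact}(b), from an anchored orbit $x$ of $K$ to an anchored generator $\alpha$. Let $u$ be its main level. For all but finitely many $s\in(-r,r)$, the loop $u_s=u(s,\cdot)$ avoids the branch values and bubble points. It inherits an anchor and has two actions, $\mathbb A_K(u_s)$ for $(K,\omega_n)$ and $\mathbb A_H(u_s)$ for $(H,\omega)$.

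Where $s\ge-r$, the density of $u^*(\omega_n+dK\wedge dt)$ is nonnegative if $\beta=1$. In general it is at least
\[
|\partial_su|^2-|\partial_su|\,|X_K|\ge-\tfrac14|X_K|^2 .
\]
Where $s\le r$, the same holds for $\omega_H$ on each of the $d$ sheets of the current. The other levels and the spheres have nonnegative area. Therefore
\[
\mathbb A_K(x)\ge\mathbb A_K(u_s)-r\|X_K\|^2,\qquad \mathbb A_H(u_s)\ge\mathbb A_H(\alpha)-rd\|X_H\|^2 .
\]
Since $\varpi^*\omega_n=\omega^{\oplus d}+dd^c\rho_n$ and $u$ is holomorphic on the neck, Stokes's theorem gives
\[
\mathbb A_K(u_s)-\mathbb A_H(u_s)=\int_{S^1}(K-H^{(d)})(t,u_s)\,dt+\frac d{ds}\int_{S^1}\rho_n(u_s)\,dt .
\]
The function $s\mapsto\int\rho_n(u_s)\,dt$ is continuous and piecewise smooth. So the average of the last term over $(-r,r)$ has absolute value at most $\|\rho_n\|/r$. Averaging the three displayed relations gives $\mathbb A_H(\alpha)\le\mathbb A_K(x)+\delta$.

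Now approximate $\bJ_\infty$ by generic smooth cobordisms from $K$ to regularizations of $(H,J)$. There are finitely many pairs $(x,\alpha)$ of equal degree up to the action of $S$. By Proposition \ref{compact}(b), for close enough approximations the continuation map raises action by at most $\delta$. By Proposition \ref{same}, this gives $\cp(H,\fJ(a))\le c(K,a;\omega_n)+\delta$. Exchanging the roles of the two half-cylinders gives the opposite inequality.
\end{proof}

\section{Proof of main results}\label{proofs}

\subsection{Proof of Theorems \ref{main} and \ref{triangle}}
\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $H$ belongs to a flat pair of type $+$. Fix a smooth $K$ and $r>0$. The forms $\omega_n$ are bounded below, so $\|X_K\|=\|dK\|_{\omega_n}$ is bounded independently of $n$. Apply Proposition \ref{action} to small generic perturbations of $K$, and let $n\to\infty$. We get
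\[
\limsup_{n\to\infty}|\cp(H,\fJ(a))-c(H^{(d)},a;\omega_n)|\le2\|K-H^{(d)}\|+C(K,H)\,r .
\]
Let $r\to0$, and then let $K\to H^{(d)}$ uniformly. This proves the formula for such $H$. These Hamiltonians are $C^0$-dense, and both sides are $d$-Lipschitz uniformly in $n$. So the formula holds for all $H$.

It remains to identify $\fJ([M])$. Among nonzero homogeneous classes with $c(0,a)\le0$, the class $[M]$ is the only one of maximal degree. On the PFH side, \ref{P4} shows that $\fe$ is homogeneous and that $\cp(0,\fe)\le0$. For a small Morse function, no anchored generator of action less than $1/2$ has larger degree than those in \ref{P4}. So $\fe$ has maximal degree among nonzero homogeneous classes with $\cp(0,\cdot)\le0$. The formula at $H=0$ now gives $\fJ([M])=\fe$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triangle}]
We have $(H\diamond G)^{(d)}=H^{(d)}\diamond G^{(d)}$. Apply the first relation in (\ref{usual}) to mean-normalized Hamiltonians, let $n\to\infty$, and use Theorem \ref{main}.
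\end{proof}

\subsection{Proof of Theorem \ref{links}}
(a) Each graded piece of $QH(\mathbb{CP}^d)$ has dimension at most one over $\mathbb F$. The classes $\fJ(h^{*i})$ and $U^i\fe$ have the same degree, and both are nonzero since $U$ is invertible on the sphere \cite{EH}. So they agree.

The torus $T=\Sym^d\uL$ is monotone, with minimal disk area $1/(d+1)$. The disk count in \cite{CHMSS} shows that its Floer homology is nonzero, over $\mathbb F$ as well. Let $\ell$ be its Lagrangian spectral invariant \cite{LZ} in $(M,\omega_n)$, and put $K=H^{(d)}$. By the definition of the link invariant, $c_\uL(H,e_\uL)=\ell(K,e_\uL)$ for large $n$. We use the following inequalities from \cite{LZ}:
\[
\ell(K,a\cdot y)\le c(K,a)+\ell(0,y),\qquad \ell(K,e_\uL)+\ell(\bar K,e_\uL)\ge\ell(0,e_\uL)=0 .
\]
The first gives $\ell(K,e_\uL)\le c(K,[M])$.

The integral class $h=[\omega_n]$ vanishes on the Lagrangian torus $T$. So $h\cdot e_\uL$ has no classical term, and $\ell(0,h\cdot e_\uL)\le-1/(d+1)$. Since $[M]=S\,[pt]*h$, we get
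\[
-\ell(K,e_\uL)\le\ell(\bar K,e_\uL)\le1+c(\bar K,[pt])-\frac1{d+1}=\frac d{d+1}-c(K,[M]),
\]
using duality in the last step. Letting $n\to\infty$ proves both bounds.

The lower bound is attained at $H=0$. For the upper bound, take an innermost disk of $\uL$; it has area $1/(d+1)$. Let $H\ge0$ be supported in it and very large on a subdisk of area $v<1/(d+1)$. Then $c_\uL(H,e_\uL)=0$ by Lagrangian control.

We use Edtmair's packing inequality \cite[Sections 1.2 and 1.5]{E1}. If a Liouville domain $X$ embeds between the graphs of $G<H$ in $\mathbb R\times S^1\times\Sigma$, then
\[
\cp(H,\fe)-\cp(G,U^k\fe)\ge c_k(X),
\]
where $c_k$ is Hutchings's elementary capacity \cite{H3}. Take $G=-\varepsilon$. The region between the graphs contains a polydisk $P(v,v')$ with $v'\ge dv$, and $c_d(P(v,v'))=dv$. Also $U^d\fe=\fJ([pt])$, so $\cp(0,U^d\fe)=0$. Letting $\varepsilon\to0$ gives $\cp(H,\fe)\ge dv$, which is arbitrarily close to $d/(d+1)$.

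(b) An admissible link has $g$ homologically independent components, and its other components are contractible. Let $L_1$ be one of the former. There is a closed one-form that is nowhere zero along $L_1$ and vanishes near the other components. For small time, its symplectic flow $\tau$ moves $L_1$ off $\uL$ and fixes the other components.

Take an autonomous $H$ with $H=0$ on $\uL$ and $H=1$ on $\tau(L_1)$. Lagrangian control gives
\[
c_\uL(mH,e_\uL)=0,\qquad c_\uL(mH\circ\tau,e_\uL)=m .
\]
On the other hand, the PFH action spectrum is unchanged along the isotopy from $mH$ to $mH\circ\tau$. By \ref{P2}, we have $\cp(mH,\mathfrak v)=\cp(mH\circ\tau,\mathfrak v)$. The two Hamiltonians have the same mean. So $\mu^{pfh}_d(\cdot,\mathfrak v)$ takes the same value on $\varphi_H$ and $\varphi_{H\circ\tau}$, while $\mu_\uL(\cdot,e_\uL)$ does not. \qed

\subsection{Quasimorphisms}

\begin{lemma}\label{field}
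If $g\ge3$ and $d=2g-2$, then $QH(M)$ contains a homogeneous idempotent $\pi\ne0$ with $\pi*QH(M)=\Lambda\pi$.
\end{lemma}
\begin{proof}
Write $A=QH(M)$, and identify homology with cohomology. The integral cohomology of $M$ is torsion free, and Macdonald's description \cite{Mac} gives
\[
\dim_\Lambda A=\sum_{i=0}^{d}\binom{2g}{i}(d-i+1)=(g-1)4^g+1 .
\]
Decompose $A=A_0\oplus A_1$ into graded ideals on which $h*$ is nilpotent and invertible, respectively. It suffices to show that $\dim A_0=1$.

Let $E$ be the cohomology of the Jacobian. It is an exterior algebra of dimension $4^g$, with top class $\Theta$. Gromov--Witten invariants of nonconstant spheres vanish when one insertion has degree one. So quantum multiplication by $E$ is the cup product.

The class $\Theta$ is dual to a generic Abel--Jacobi fibre $F\cong\mathbb{CP}^{g-2}$. Holomorphic spheres that meet $F$ lie in $F$. They are regular, because the normal bundle of $F$ is trivial. Hence $h*$ acts on the linearly independent classes $\Theta,\Theta h,\dots,\Theta h^{g-2}$ as it does in $QH(\mathbb{CP}^{g-2})$. In particular, these classes lie in $A_1$.

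Let $v_i$ be the projection of $h^i$ to $A_1$, so that $\Theta v_i=\Theta h^i$. A nonzero $E\otimes\Lambda$-linear relation among $v_0,\dots,v_{g-2}$ could be multiplied by an element of $E$ to give a nonzero relation among the $\Theta v_i$. So the $v_i$ generate a free module. Thus $\dim A_1\ge(g-1)4^g$ and $\dim A_0\le1$.

If $A_0=0$, then $h*$ is an invertible operator of degree two on a $\Lambda$-vector space graded modulo $2(g-1)$. This forces $g-1$ to divide $\dim A$, which is impossible for $g\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
Put $\mathfrak f=\fJ(\pi)$. The class $\pi$ has homological degree $2d$, and $S$ has degree $d$. Hence $c(0,\pi)\le2$.

In the duality formula (\ref{usual}) for $c(\bar K,\pi)$, it suffices to consider classes $a'$ of degree zero. If $\Pi(\pi,a')\ne0$, then $a'*\pi\ne0$, so $a'*\pi=S^{-2}\pi$ by Lemma \ref{field}. Thus $c(K,\pi)-2\le c(K,a')+2$. It follows that $c(K,\pi)+c(\bar K,\pi)\le4$ for every $n$.

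The group $Ham(\Sigma,\omega)$ is simply connected. By Theorem \ref{main}, the function $c=\cp(\cdot,\mathfrak f)$ on it satisfies $c(\varphi)+c(\varphi^{-1})\le4$. By Theorem \ref{triangle} it is subadditive. Therefore
\[
c(\varphi)+c(\psi)-4\le c(\varphi\psi)\le c(\varphi)+c(\psi).
\]
So its homogenization is a homogeneous quasimorphism, and it inherits the Hofer-Lipschitz property of $c$.

For the last formula we use the displacement argument of \cite{CHS1}. Choose a Hamiltonian $G$ and an open set $D$ with $\varphi_G^i(D)\cap D=\emptyset$ for the iterates $1\le i\le d$. Every sufficiently small disk admits such a $G$. If $H$ is supported in $D$, then the orbits of $\varphi_H\varphi_G$ of period at most $d$ avoid $D$. So $H\diamond G$ and $G$ have the same action spectrum.

Applying \ref{P2} to the family $rH\diamond G$, $r\in[0,1]$, gives $\cp(H\diamond G,\mathfrak f)=\cp(G,\mathfrak f)$. Hence $\cp(H,\mathfrak f)$ is bounded uniformly over all $H$ supported in $D$. Applying this to the iterates of $H$ and subtracting the mean gives the formula.

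Finally, a surface of genus two has an unbranched double cover of genus three. Lifting Hamiltonians defines a Hofer-Lipschitz homomorphism between the two Hamiltonian groups. The preimage of a small disk is a set $D$ as above, so the pulled back quasimorphism is nonzero.
\end{proof}

\section{Remaining questions}\label{open}
We do not treat $\eta$-admissible links with $\eta>0$. They correspond to a different K\"ahler class on $M$, and Proposition \ref{action} does not apply to them.

The product on PFH in Theorem \ref{triangle} is transported from $QH(M)$. We have not compared it with a product defined by Seiberg--Witten cobordism maps.

Finally, Theorem \ref{links}(b) shows that no single link computes a PFH invariant in positive genus. We do not know whether $\mu_d^{pfh}(\cdot,\fe)$ is the supremum of the homogenized link invariants over all $0$-admissible links when $d>2g-2$.

\end{document}
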